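\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}
\renewcommand{\L}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\oo}{\infty}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\varnothing}
\newcommand{\se}{\subseteq}
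\newcommand{\crit}{\mathrm{c}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Power laws for the critical magnetization]
{Power-law bounds on the critical magnetization\\
in the quantum Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the magnetization of the two-dimensional
transverse-field Ising model at positive temperature vanishes at the
critical point, and that it does so at a polynomial rate.  This is the
case left open by Bj\"ornberg.  For ground states in dimension
$d\geq2$, and at positive temperature in dimension $d\geq3$, we prove
that the critical magnetization is at most $\g^{1/5}$ in a field $\g$
and at most $n^{-1/2}$ in a box of radius $n$ with plus boundary
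condition, up to logarithmic factors.  These exponents are new also
for the classical three-dimensional Ising model.  The proofs combine
a new inequality for random currents with reflection positivity.
\end{abstract}

\maketitle

\section{Introduction}\label{intro_sec}

Our subject is the magnetization of the transverse-field Ising
model~\cite{lsm} at and near its critical point.  For the classical
nearest-neighbour Ising model, continuity of the magnetization is due
to Onsager and Yang~\cite{onsager,yang} for $d=2$, to Aizenman and
Fern\'andez~\cite{af} for $d\geq4$, and to Aizenman, Duminil-Copin and
Sidoravicius~\cite{adcs} for $d=3$.  Bj\"ornberg~\cite{bjo_van} carried
the method of~\cite{adcs} over to the quantum model.  His theorem covers
ground states for $d\geq2$ and positive temperatures for $d\geq3$, and
gives no rate.  It leaves open the case of positive temperature in two
dimensions, where there is no exact solution and the infrared bound is
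not integrable.  Here we settle that case, and obtain power-law bounds
in all the cases.  We begin with the definitions.

Let $d\geq2$ and $\L_n=\{-n,\dotsc,n\}^d$.  For a finite
$\L\se\ZZ^d$ consider the operator
\[
H_\L=-\l\sum_{xy\in\L}\s^{(3)}_x\s^{(3)}_y
-\d\sum_{x\in\L}\s^{(1)}_x-\g\sum_{x\in\L}\s^{(3)}_x
\]
on $\bigotimes_{x\in\L}\CC^2$.  Here $\s_x^{(1)},\s_x^{(3)}$ are Pauli
matrices acting at $x$, the symbol $xy$ stands for a pair of
neighbours, and $\l,\d,\g\geq0$.  The state at inverse temperature
$\b<\oo$ is $\el Q\er_{\L,\b}=\tr(Qe^{-\b H_\L})/\tr(e^{-\b H_\L})$,
and the ground state ($\b=\oo$) is its limit as $\b\to\oo$.
We fix $\b$ and $\d$, with $\d>0$ if $\b=\oo$.  The choice $\d=0$,
$\b<\oo$ is allowed and gives the classical model.  Put
\[
M(\l,\g)=\lim_{n\to\oo}\el\s^{(3)}_0\er_{\L_n,\b},\qquad
M^+(\l)=\lim_{\g\downarrow0}M(\l,\g).
\]
The \emph{critical point} $\l_\crit=\inf\{\l:M^+(\l)>0\}$ is positive
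and finite, see~\cite{bjogr}.  We also let $m_n(\l)$ be the value of
$\el\s^{(3)}_0\er_{\L_n,\b}$ at $\g=0$ with \emph{plus boundary
condition}.  This means that $-\l\s^{(3)}_x$ is added to $H_{\L_n}$
for each pair of neighbours $x\in\L_n$, $y\notin\L_n$.

Our main results are the following two theorems.

\begin{theorem}\label{two_thm}
Let $d=2$ and $\b<\oo$.  Then $M^+(\l_\crit)=0$.  Moreover, there are
an absolute constant $a>0$ and a constant $C=C(\b,\d)$ such that, for
all $\g,\eps>0$ and $n\geq1$,
\[
M(\l_\crit,\g)\leq C\g^a,\qquad
M^+(\l_\crit+\eps)\leq C\eps^a,\qquad
m_n(\l_\crit)\leq Cn^{-a}.
\]
At $\l=\l_\crit$, $\g=0$ the infinite-volume two-point function
satisfies $\el\s^{(3)}_0\s^{(3)}_x\er\leq C\|x\|^{-a}$ for $x\neq0$.
\end{theorem}

\begin{theorem}\label{three_thm}
Let $\b=\oo$ and $d\geq2$, or $\b<\oo$ and $d\geq3$.  There is
$C=C(d,\b,\d)$ such that, for all $\g,\eps\in(0,\frac12]$ and $n\geq2$,
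\begin{align*}
M(\l_\crit,\g)&\leq C\g^{1/5}\,|\log\g|^{2/5},\\
M^+(\l_\crit+\eps)&\leq C\eps^{1/4}\,|\log\eps|^{1/2},\\
m_n(\l_\crit)&\leq Cn^{-1/2}\,(\log n)^{3/2}.
\end{align*}
\end{theorem}

By the criterion recalled in~\cite[Section~2.1]{bjo_van},
Theorem~\ref{two_thm} implies that the infinite-volume state at the
critical point is unique.  For $\d=0$ the theorem follows from the
classical planar theory; the new case is $\d>0$.

Theorem~\ref{three_thm} is of most interest for the ground state in
$d=2$ and for positive temperature in $d=3$.  We know of no earlier
rate in these cases when $\d>0$.  For the classical model in $d=3$,
polynomial decay of $m_n(\l_\crit)$ was listed as an open problem by
van Engelenburg, Garban, Panis and Severo~\cite{egps}.  It was proved
very recently by Pei~\cite{pei}, using quantitative uniqueness of large
clusters.  Pei obtains $m_n(\l_\crit)\leq Cn^{-c}$ for $c<1/88128$ and
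$M(\l_\crit,\g)\leq C\g^{c/(2+c)}$, as well as any exponent below
$1/68$ for the infinite-volume {\sc fk} one-arm probability.  The
latter probability is at most $m_{n-1}(\l_\crit)$, so
Theorem~\ref{three_thm} improves all three bounds.  Our exponents
$\frac15,\frac14,\frac12$ may be compared with the predicted values
$0.209$, $0.326$, $0.518$, see~\cite{kpsv}.  In the classical model
with $d\geq4$, better exponents than ours are known~\cite{af,egps}.
The exponent $a$ in Theorem~\ref{two_thm} is very small, and we make no
attempt to optimize it.

When $d=2$ and $\b<\oo$ the space--time system is a slab.  For
Bernoulli percolation on slabs, continuity was proved
in~\cite{dst}.  For non-planar two-dimensional Ising models of finite
range it was posed as a problem in~\cite[Question~7.1]{adtw}.  Our
proof needs reflection positivity and does not answer that question
in general.

There are two ingredients.  The first, Proposition~\ref{key_prop},
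holds for every finite Ising ferromagnet.  It says that distant spins
contribute little to the susceptibility if the sign of the external
field can be read off from the spins along any long path.  Its proof
uses random currents and backbones~\cite{aiz82,af}.  One step,
Lemma~\ref{overlap_lem}, is a double-current relative of the
information--percolation bounds of~\cite{abbe,ekps,pw}.  Together with
the infrared bound of~\cite{bjo_irb}, this ingredient already gives
Theorem~\ref{three_thm}, without using the results
of~\cite{adcs,bjo_van} on continuity.

The second ingredient, Proposition~\ref{block_prop}, replaces the
infrared bound in two dimensions.  It shows that block averages of the
spins change slowly from one scale to the next, in every $L^p$ norm.
It can be seen as a higher-moment form of the sliding-scale infrared
bound of Aizenman and Duminil-Copin~\cite{adc}, which also rests on
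diagonal reflections.

Section~\ref{graph_sec} contains the first ingredient and its
consequences, and Section~\ref{block_sec} the second.  The theorems
are proved in Section~\ref{proof_sec}.  An inequality for reversible
Markov chains is deferred to the Appendix.  We write $\|x\|$ for the
supremum norm on $\ZZ^d$, $\|X\|_p$ for the $L^p$ norm of a random
variable, and $\el X;Y\er=\el XY\er-\el X\er\el Y\er$.  The constants
$c,C$ may change from line to line.

\section{Graphical representations}\label{graph_sec}

We first recall how the quantum model is obtained as a limit of
classical ones.  We then prove the basic inequality for classical
models, and transfer it to the limit.

\subsection{Space--time spin representation}\label{spin_sec}

Let $I_\b=\RR/\b\ZZ$ if $\b<\oo$ and $I_\oo=\RR$, and let
$\KK=\ZZ^d\times I_\b$.  Integrals over $\KK$ are with respect to
counting measure times Lebesgue measure.  For $z=(x,t)\in\KK$ put
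$\|z\|=\|x\|$ if $\b<\oo$, and $\|z\|=\max(\|x\|,|t|)$ if $\b=\oo$.
It will be useful to let the field $\g$ act only on a set $U\se\ZZ^d$.

A \emph{region} is a set $\L\times I$ with $\L$ finite, where
$I=I_\b$ if $\b<\oo$ and $I$ is a bounded interval otherwise.  Let
$\s(x,\cdot)$, $x\in\L$, be independent stationary $\pm1$-valued
processes which flip at rate $\d$, conditioned to be periodic if
$\b<\oo$.  The space--time Ising measure is obtained by weighting
their law with
\[
\exp\Big(\l\sum_{xy\in\L}\int_I\s(x,t)\s(y,t)\,dt
+\g\sum_{x\in\L\cap U}\int_I\s(x,t)\,dt\Big).
\]
Its correlation functions are the imaginary-time correlation functions
of the $\s^{(3)}_x$, after letting $I\uparrow\RR$ if $\b=\oo$;
see~\cite{bjo_phd,bjo_van}.  By the Lie--Trotter formula they are the
limits as $\eps\to0$ of those of a \emph{discretized model}.  This is
the classical Ising model on $\L\times(I\cap\eps\ZZ)$ with spatial
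couplings $\eps\l$, fields $\eps\g\one_U$, and temporal couplings $J$
given by $\tanh J=e^{-2\eps\d}$.  We take $\b/\eps$ to be an integer
if $\b<\oo$, and $1/\eps$ to be an integer otherwise.

The following properties of ferromagnets in nonnegative fields pass
to the limit.
\begin{itemize}
\item \emph{Griffiths' inequalities}~\cite{ks}.  Correlation functions
are nonnegative, and nondecreasing in the couplings, the fields and
the region.  Also $\el\s(z);\s(z')\er\geq0$.
\item \emph{The {\sc ghs} inequality}~\cite{ghs}.  The covariances
$\el\s(z);\s(z')\er$ are nonincreasing in the fields.  Hence
$\el\s(z)\er$ is concave in $\g$ and subadditive in $U$.
\item \emph{Newman's Gaussian inequality}~\cite{newman}.  If $X$ is a
linear combination of spins with nonnegative coefficients, then
$\el X^{2j}\er\leq(2j-1)!!\,\el X^2\er^j$.  (A field is treated as
a coupling to one additional spin, which does not affect even
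moments.)  Thus $\|X\|_p\leq C_p\|X\|_2$.
\end{itemize}
As the region increases to $\KK$ the correlation functions increase,
and their limits do not depend on how this is done.  We denote the
limiting law by $\mu_{\g,U}$ and its expectation by
$\el\cdot\er_{\g,U}$, and we omit $U$ when $U=\ZZ^d$.  In particular
$M(\l,\g)=\el\s(0)\er_\g$.  The limiting correlation functions are
left-continuous in $\l$, being suprema of continuous nondecreasing
functions.  Finally, Griffiths' inequalities give
$\el\s(x,s)\s(x,t)\er\geq e^{-2\d|s-t|}$ in all these models.  So
correlation functions are equicontinuous in the time variables, and
both limits (in $\eps$ and in the region) are uniform when the points
range over a bounded set.

\subsection{Currents and backbones}\label{current_sec}

Consider a finite graph with vertex set $V\cup\{\G\}$, edge set $E$
and couplings $J_e>0$.  The spin of the \emph{ghost} $\G$ is fixed to
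be $+1$, so that $h_y=J_{y\G}$ is the field at $y$; we put $h_y=0$ if
$y\G\notin E$.  In this subsection $\mu$ and $\el\cdot\er$ refer to
this Ising model.  For $A\se V$ and $\tau\in\{\pm1\}^A$ let
$\mu(\tau)=\mu(\s|_A=\tau)$, and define
\[
\cB(A)=\sum_{\tau\in\{\pm1\}^A}\sqrt{\mu(\tau)\mu(-\tau)}.
\]
This is the Bhattacharyya overlap of the laws of $\s|_A$ for the two
signs of the field.  If $f$ is an odd function of $\s|_A$, then
$f\leq0$ on at least one of $\tau,-\tau$.  Hence, by the
Cauchy--Schwarz inequality,
\begin{equation}\label{odd_eq}
\cB(A)\leq2\sum_{\tau:f(\tau)\leq0}\sqrt{\mu(\tau)\mu(-\tau)}
\leq2\mu(f\leq0)^{1/2}.
\end{equation}

\begin{proposition}\label{key_prop}
Let $o\in V$ and $W\se V\sm\{o\}$.  Then
\[
\sum_{y\in W}\frac{1-e^{-2h_y}}{2}\,\el\s_o;\s_y\er
\leq\el\s_o\er\max_A\cB(A),
\]
where $A$ ranges over the vertex sets of walks in $V$ from $o$ to $W$.
\end{proposition}

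We need some standard notation~\cite{aiz82,af}.  A \emph{current} is a
function $\bn:E\to\{0,1,\dotsc\}$, viewed also as a multigraph.  Its
weight is $w(\bn)=\prod_eJ_e^{\bn_e}/\bn_e!$, and its set
$\partial\bn$ of \emph{sources} consists of the vertices of odd
degree.  For $F\se E$ let $Z(F)$ be the average over
$\s\in\{\pm1\}^V$ of $\exp(\sum_{xy\in F}J_{xy}\s_x\s_y)$.  This is
the total weight of sourceless currents on $F$.  Also
\[
Y(F):=\frac{Z(F)}{\prod_{e\in F}\cosh J_e}
=\sum_{\eta\se F:\,\partial\eta=\es}t^\eta,
\qquad\mbox{where }t^\eta=\prod_{e\in\eta}\tanh J_e.
\]

For a vertex set $K\ni\G$, let $E_K$ be the set of edges with no
endpoint in $K$.  Let $\mu_K$ and $\el\cdot\er_K$ refer to the Ising
model on $(V\sm K,E_K)$, which has no field.  The probability that $K$
is the cluster of $\G$, in the sum of two independent sourceless
currents, is
\begin{equation}\label{pK_eq}
p(K)=w_K\,Z(E_K)^2/Z(E)^2.
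\end{equation}
Here $w_K$ is the total weight of the pairs of sourceless currents
inside $K$ whose sum connects $K$.  It depends only on the edges with
both endpoints in $K$.  By the switching lemma,
$Z(E)^2\el\s_o;\s_y\er$ is the total weight of the pairs with
$\partial\bn_1=\{o,y\}$ and $\partial\bn_2=\es$ such that
$\bn_1+\bn_2$ does not connect $o$ to $\G$.  Summing over the cluster
of $\G$ gives
\begin{equation}\label{trunc_eq}
\el\s_o;\s_y\er=\sum_{K\not\ni o,y}p(K)\el\s_o\s_y\er_K.
\end{equation}

\begin{lemma}\label{overlap_lem}
For every $A\se V$ we have $\sum_{K:K\cap A=\es}p(K)\leq\cB(A)^2$.
\end{lemma}

\begin{proof}
Fix $\tau\in\{\pm1\}^A$ and put $\tau_\G=1$.  Expanding the indicator
$\prod_{x\in A}\frac12(1\pm\tau_x\s_x)$ gives
\[
Z(E)^2\mu(\tau)\mu(-\tau)=4^{-|A|}\sum_{\bn_1,\bn_2}
w(\bn_1)w(\bn_2)\,(-1)^{|\partial\bn_2\cap A|}
\prod_{x\in\partial(\bn_1+\bn_2)}\tau_x,
\]
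where both currents have all their sources in $A\cup\{\G\}$.  Fix
$\bn=\bn_1+\bn_2$.  Since
$w(\bn_1)w(\bn_2)=w(\bn)\prod_e\binom{\bn_e}{(\bn_2)_e}$, we may
regard $\bn_2$ as a subgraph of the multigraph $\bn$, each subgraph
having weight $w(\bn)$.  Suppose that $\bn$ contains a path from $\G$
to $A$.  Taking the symmetric difference of $\bn_2$ with one such
path is an involution which changes the sign of the summand, so
$\bn$ contributes nothing.

Otherwise the cluster $K$ of $\G$ avoids $A$.  By parity it then
contains no source of either current, and $|\partial\bn_2\cap A|$ is
even.  The sum factorizes over $K$ and its complement, and we obtain
\[
\mu(\tau)\mu(-\tau)=\sum_{K:K\cap A=\es}p(K)\,\mu_K(\tau)^2.
\]
Since $\sum_\tau\mu_K(\tau)=1$, the lemma follows from the triangle
inequality in $L^2(p)$, applied to the functions
$K\mapsto\mu_K(\tau)\one\{K\cap A=\es\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key_prop}]
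At each vertex fix an order on the incident edges, with the edge to
$\G$ first if there is one.  Let $y\neq o$ be a vertex, possibly $\G$,
and let $\eta\se E$ satisfy $\partial\eta=\{o,y\}$.  Starting at $o$,
inspect in order those edges at the current vertex which have not yet
been inspected, and move along the first one that lies in $\eta$.
Stop on reaching $y$.  By parity such an edge exists at every step.
The resulting walk $\om$ is the \emph{backbone} of $\eta$.

Let $\Omega_y$ be the set of possible backbones.  The set $\bar\om$ of
inspected edges is determined by $\om$, and $\eta$ has backbone $\om$
if and only if $\eta\cap\bar\om=\om$.  Therefore
\[
\el\s_o\s_y\er=\sum_{\om\in\Omega_y}\rho(\om),\qquad
\rho(\om)=t^\om\,\frac{Y(E\sm\bar\om)}{Y(E)}.
\]
Restricting to $\eta\se E_K$ gives in the same way
\[
\el\s_o\s_y\er_K=\sum_{\om\in\Omega_y:\,\om\cap K=\es}\rho_K(\om),
\qquad\rho_K(\om)=t^\om\,\frac{Y(E_K\sm\bar\om)}{Y(E_K)},
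\]
where $\om\cap K=\es$ means that $\om$ visits no vertex of $K$.

Fix $\om$ avoiding $\G$, and let $p_\om$ be the
distribution~\eqref{pK_eq} for the graph with edge set $E\sm\bar\om$.
Every edge of $\bar\om$ has an endpoint on $\om$.  So if
$\om\cap K=\es$, the factor $w_K$ is the same for $p_\om$ and $p$, and
\[
p_\om(K)=p(K)\Big(\frac{\rho_K(\om)}{\rho(\om)}\Big)^2
\prod_{e\in\bar\om\sm E_K}\cosh^2J_e.
\]
As $p_\om$ has total mass one, it follows that
$\sum_{K:\om\cap K=\es}p(K)\rho_K(\om)^2\leq\rho(\om)^2$.  The
Cauchy--Schwarz inequality and Lemma~\ref{overlap_lem} now give
\[
\sum_{K:\,\om\cap K=\es}p(K)\rho_K(\om)\leq\rho(\om)\cB(\om),
\]
where $\cB$ is applied to the vertex set of $\om$.
By~\eqref{trunc_eq},
\begin{equation}\label{backbone_eq}
\el\s_o;\s_y\er\leq\sum_{\om\in\Omega_y:\,\G\notin\om}\rho(\om)\cB(\om).
\end{equation}

Now let $h_y>0$ and let $\om\in\Omega_y$ avoid $\G$.  The edge $y\G$
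is not in $\bar\om$.  Appending it to $\om$ gives a backbone
$\om'\in\Omega_\G$ whose set of inspected edges is
$\bar\om\cup\{y\G\}$.  For $e\in F$ we have
$Y(F)\leq(1+\tanh J_e)Y(F\sm\{e\})$, because the ratio
$Y(F)/Y(F\sm\{e\})$ is one plus $\tanh J_e$ times a correlation.  Hence
\[
\rho(\om')\geq\frac{\tanh h_y}{1+\tanh h_y}\,\rho(\om)
=\frac{1-e^{-2h_y}}{2}\,\rho(\om).
\]
The map $(y,\om)\mapsto\om'$ is injective, and
$\sum_{\om'\in\Omega_\G}\rho(\om')=\el\s_o\er$.  Combining this
with~\eqref{backbone_eq} completes the proof.
\end{proof}

By continuity the proposition remains true if some couplings inside
$V$ are infinite, as happens in the discretized model when $\d=0$.

\subsection{Differential inequalities}\label{diff_sec}

We return to the space--time model.  For an integer $L\geq1$, an
\emph{$L$-chain} is a sequence $\bz=(z_1,\dotsc,z_L)$ in $\KK$ with
$\|z_j\|=j$ for all $j$.  Note that $\|z_i-z_j\|\geq|i-j|$.  Put
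\[
\bar\s_\bz=\frac1L\sum_{j=1}^L\s(z_j),\qquad
v_L=\sup_\bz\el\bar\s_\bz^2\er_0,
\]
where the supremum is over $L$-chains and the field is zero.  By the
{\sc ghs} inequality, $v_L$ bounds the variance of $\bar\s_\bz$ under
each $\mu_{\g,U}$.  A prime will denote the right derivative in $\g$.

\begin{proposition}\label{diff_prop}
Let $u(\g)=\el\s(0)\er_{\g,U}$.  For all $\g>0$ and $L\geq1$,
\[
\g u'(\g)\leq
\g\int_{\substack{z\in U\times I_\b\\ \|z\|\leq L}}
\el\s(0);\s(z)\er_{\g,U}\,dz
+2u(\g)\sup_\bz\mu_{\g,U}(\bar\s_\bz\leq0)^{1/2},
\]
the supremum being over $L$-chains.
\end{proposition}

\begin{proof}
In a discretized model the derivative of $\el\s(0)\er$ is $\eps$ times
the sum of $\el\s(0);\s(z)\er$ over the vertices $z\in U\times I_\b$.
Apply Proposition~\ref{key_prop} to the set $W$ of those vertices
with $\|z\|>L$, noting that $\frac12(1-e^{-2\eps\g})\sim\eps\g$.
Any walk from $0$ to $W$ contains an $L$-chain $\bz$, so we may
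use~\eqref{odd_eq} with $f=\bar\s_\bz$.  This gives the discrete form
of the inequality, up to a factor tending to $1$ as $\eps\to0$.

Let $\eps\to0$, and then let the region increase to $\KK$.  The
probability of $\{\bar\s_\bz\leq0\}$ is a fixed linear combination of
correlation functions of $z_1,\dotsc,z_L$, so it converges uniformly
in $\bz$.  Thus the right-hand side converges.  On the left, we use
that if concave functions $u_n$ converge pointwise to $u$, then
$u'\leq\liminf u_n'$.
\end{proof}

The next two lemmas reduce the bounds on $m_n$ and $M^+$ to bounds on
$M(\l,\g)$ and $v_L$.  The second is a form of the extrapolation
principle of~\cite{abf,af}.

\begin{lemma}\label{boundary_lem}
For $n\geq2$ and $0<s\leq d\l$,
\[
m_n(\l)\leq M(\l,s)+4d\sqrt{v_{n-1}}\,\log(d\l/s).
\]
\end{lemma}

\begin{proof}
Take $U=\{x:\|x\|\geq n\}$.  By Griffiths' inequalities,
$m_n(\l)\leq u(d\l)$ and $u(s)\leq M(\l,s)$.  The set $U$ is a union of
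$2d$ congruent half-spaces $U_i$, so subadditivity gives
$\el\s(0)\er_{\g,U_i}\geq u(\g)/2d$.  For every $x\in\ZZ^d$ there is an
$i$ with $x+U_i\se U$.  Hence $\el\s(z)\er_{\g,U}\geq u(\g)/2d$ for all
$z\in\KK$, and Chebyshev's inequality gives
\[
\mu_{\g,U}(\bar\s_\bz\leq0)\leq(2d)^2v_L/u(\g)^2.
\]
For $L=n-1$ the integral in Proposition~\ref{diff_prop} vanishes.
Thus $\g u'(\g)\leq4d\sqrt{v_{n-1}}$, and we integrate from $s$ to
$d\l$.
\end{proof}

\begin{lemma}\label{extra_lem}
If $\eps,m>0$ and $M(\l,3d\eps m)<m$, then $M^+(\l+\eps)\leq m$.
\end{lemma}

\begin{proof}
In a bounded region the {\sc ghs} inequality gives
\[
\partial_\l\el\s(z)\er\leq
2d\,\Big(\max_{z'}\el\s(z')\er\Big)\,\partial_\g\el\s(z)\er.
\]
Move along the segment $s\mapsto(\l+s,\,dm(3\eps-2s))$,
$0\leq s\leq\eps$, in the $(\l,\g)$-plane.  At $s=0$ the maximum is
less than $m$.  As long as it is at most $m$, every $\el\s(z)\er$ is
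nonincreasing in $s$, so the maximum never reaches $m$.  In the
infinite-volume limit we get $M(\l+\eps,d\eps m)\leq m$.
\end{proof}

\section{Block spins in two dimensions}\label{block_sec}

In this section $d=2$, $\b<\oo$, and we work under $\mu=\mu_\g$ with
arbitrary $\l,\g>0$.  All constants are absolute, apart from a
dependence on $p$ which is shown by a subscript.  We abbreviate
$M=M(\l,\g)$ and $h=\b\g$, and write
\[
G(z)=\el\s(0)\s(z)\er,\qquad G(n)=G((ne_1,0)).
\]
When the time coordinate is zero we omit it.  The averages over
squares and segments that we need are
\[
B_L(x,t)=\frac1{L^2}\sum_{y\in\{0,\dotsc,L-1\}^2}\s(x+y,t),\qquad
g(r)=\Big\|\frac1r\sum_{i=0}^{r-1}\s(ie_1)\Big\|_2^2,
\]
and $B_L=B_L(0)$.  Note that $G$ and $g$ are not truncated.

\subsection{The two-point function}\label{rp_sec}

The measure $\mu$ is invariant under the symmetries of $\ZZ^2$ and
of the circle $I_\b$.  It is reflection positive~\cite{fils} in the
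lines $x_1=j/2$, $x_2=j/2$ and $x_1\pm x_2=j$, for $j\in\ZZ$, since
this is so in regions symmetric about the line in question.

Let $\cH_0$ be the Osterwalder--Schrader space of the half-plane
$\{x_1\geq0\}$.  It is obtained from functions of the spins in that
half-plane by means of the inner product
$\el\overline{\Theta F}\,F'\er$, where $\Theta$ is reflection in the
line $x_1=0$.  Translation by $e_1$ acts on $\cH_0$ as a self-adjoint
operator $T$ with $0\leq T\leq1$.  Translation by $e_2$ acts as a
unitary operator commuting with $T$.  The unit vectors $\s(0,t)$ all
have the same joint spectral measure $\nu$, on
$[0,1]\times(-\pi,\pi]$.  So for $x_1\geq0$,
\begin{equation}\label{spec_eq}
G(x,t)=\int\theta^{x_1}e^{iqx_2}\,\nu_t(d\theta,dq),
\qquad\nu_0=\nu,\quad|\nu_t|\leq\nu.
\end{equation}
It follows that $G(n)$ is nonincreasing and $G(z)\leq G(\|z\|)$.
The former property gives
\begin{equation}\label{g_eq}
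\frac1r\sum_{n=0}^{r-1}G(n)\leq g(r)\leq\frac2r\sum_{n=0}^{r-1}G(n),
\end{equation}
and hence
\begin{equation}\label{g2_eq}
G(R)\leq g(r)\quad\mbox{and}\quad\sum_{n=0}^RG(n)\leq2Rg(r)
\qquad\mbox{for }R\geq r.
\end{equation}
The diagonal reflections yield a lattice version of the relativistic
spectrum condition.

\begin{lemma}\label{cone_lem}
We have $\theta\leq e^{-c|q|}$ for $\nu$-almost every $(\theta,q)$.
\end{lemma}

\begin{proof}
Let $f_\pm=e_1\pm e_2$.  In the Osterwalder--Schrader space of
$\{x_1+x_2\geq0\}$, translation by $f_+$ is a self-adjoint contraction
$\tilde T$.  It is nonnegative, by reflection positivity in the line
$x_1+x_2=1$.  For $m\geq0$ and $m'\in\ZZ$, the number $G(mf_++m'f_-)$
is the matrix element of $\tilde T^m$ between the unit vectors $\s(0)$
and $\s(m'f_-)$.  For integers $s,j\geq1$ we have
$\|\tilde T^{sj}(1-\tilde T^s)^j\|\leq4^{-j}$, and so
\[
\Big|\sum_{a=0}^j(-1)^a\binom ja
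G\big(s(j+a)f_++m'f_-\big)\Big|\leq4^{-j}.
\]
Put $\zeta=(\theta e^{iq})^s$.  By~\eqref{spec_eq},
\begin{multline*}
\int|\zeta(1-\zeta)|^{2j}d\nu\\
=\sum_{a,b=0}^j(-1)^{a+b}\binom ja\binom jb
G\big(s(j+a)f_++s(j+b)f_-\big)\leq2^{-j}.
\end{multline*}
Letting $j\to\oo$ shows that, almost everywhere,
$|\zeta(1-\zeta)|^2\leq\frac12$ for every $s$.  Given $q\neq0$, choose
$s=\lceil\pi/(2|q|)\rceil$.  Then $\pi/2\leq s|q|\leq3\pi/2$, so
$|1-\zeta|\geq1$ and $\theta^{2s}\leq\frac12$.  Hence
$\theta\leq2^{-|q|/3\pi}$.
\end{proof}

Let $n\geq1$ and $y\in\ZZ^2$ with $\|y\|\leq n/2$.  By
Lemma~\ref{cone_lem}, almost everywhere
\[
|\theta^{n+y_1}e^{iqy_2}-\theta^n|
\leq C\|y\|\,\theta^{n/2}\log(1/\theta)
\leq C\|y\|\,\theta^{n/4}/n.
\]
Together with~\eqref{spec_eq} and symmetry, this gives the gradient
estimate
\begin{equation}\label{grad_eq}
|G(z+y)-G(z)|\leq C\frac{\|y\|}{\|z\|}\,G(\lfloor\|z\|/4\rfloor),
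\qquad0<\|y\|\leq\|z\|/2,
\end{equation}
where $z+y$ is the spatial translate of $z\in\KK$.

On large scales the fluctuations are controlled by the field.  The
next proof uses a standard double-commutator estimate, as
in~\cite{dls}.

\begin{lemma}\label{var_lem}
For all $L,n\geq1$,
\[
\Var(B_L)\leq\frac{M/h+\b\d}{L^2},\qquad
G(n)\leq M^2+\frac{4(M/h+\b\d)}{n^2}.
\]
\end{lemma}

\begin{proof}
Let $F(t)=\el B_L(0,0);B_L(0,t)\er$.  Concavity in $\g$ in bounded
regions and Fatou's lemma give $\int_\KK\el\s(0);\s(z)\er dz\leq M/\g$.
Therefore $\b^{-1}\int_0^\b F\leq M/(hL^2)$.

In a finite volume $\L$, let $B$ be the average of the $\s^{(3)}_x$
over the square.  Up to an additive constant, the analogue of $F$ is
$\el e^{tH_\L}Be^{-tH_\L}B\er_{\L,\b}$.  This is convex on $[0,\b]$,
and its derivative at $0$ is
\[
-\tfrac12\el[B,[H_\L,B]]\er_{\L,\b}
=-2\d L^{-4}\sum_x\el\s^{(1)}_x\er_{\L,\b}\geq-2\d L^{-2},
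\]
the sum being over the square.  Thus $F(0)\leq F(t)+2\d t/L^2$.
Averaging over $t\in[0,\b]$ proves the first claim.

The Messager--Miracle-Sol\'e inequalities~\cite{mms}, applied to the
discretized models, give $G(x)\geq G(|x_1|+|x_2|)$.  So
$G(n)\leq\|B_L\|_2^2$ for $L=\lfloor n/2\rfloor+1$, and the second
claim follows.
\end{proof}

\subsection{Increments between scales}\label{incr_sec}

\begin{proposition}\label{block_prop}
Let $r,k\geq1$ be integers and $L=2^kr$.  For every $p\geq2$,
\[
\|B_{2L}-B_L\|_p\leq C_p\sqrt{g(r)/k}.
\]
\end{proposition}

The idea is as follows.  The rows form a reversible Markov chain.  So
a large increment at scale $L$ requires a large quadratic variation at
each of the $k$ scales between $r$ and $L$.  On the other hand,
Lemma~\ref{cone_lem} and Parseval's identity bound the sum of these
quadratic variations independently of $k$.

\begin{proof}
Write $g=g(r)$.  By symmetry and the triangle inequality it is enough
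to estimate
\[
X=B_L(Le_2)-B_L=\frac1L\sum_{y=0}^{L-1}\big(\phi(y+L)-\phi(y)\big),
\quad\phi(y)=\frac1L\sum_{x=0}^{L-1}\s(xe_1+ye_2).
\]
In what follows $\ell$ ranges over the $k$ values $r,2r,\dotsc,L/2$.
Define
\[
Q=\sum_\ell\frac1\ell\sum_{y=0}^{2L-1}\big(\phi(y+\ell)-\phi(y)\big)^2.
\]

\emph{Step 1: reduction to $Q$.}
Consider the model on a vertical strip $\{|x_1|\leq N\}$ with $N\geq L$,
obtained as a limit of long rectangles.  Its row-to-row transfer kernel,
acting on the space--time configurations of a row, is symmetric and
bounded away from $0$ and $\oo$.  By the Perron--Frobenius--Jentzsch
theorem the rows form a stationary reversible Markov chain.  So does
the sequence formed by every $\ell$-th row.  Apply
Lemma~\ref{rev_lem} of the Appendix and let $N\to\oo$.  This gives, for
all real $u$ and all $y$ and $\ell$,
\[
\Big\el\exp\Big(u\big(\phi(y+L)-\phi(y)\big)-\frac{u^2}2
\sum_{j=0}^{L/\ell-1}
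\big(\phi(y+j\ell+\ell)-\phi(y+j\ell)\big)^2\Big)\Big\er\leq1.
\]
We average the exponents over $0\leq y<L$ and over $\ell$, using
Jensen's inequality.  For given $\ell$, an integer can be written as
$y+j\ell$ in at most $L/\ell$ ways.  Hence
$\el\exp(uX-u^2Q/2k)\er\leq1$.  The choices $u=\pm\sqrt{k/g}$ give
\[
\mu\big(|X|\geq s\sqrt{g/k}\big)\leq2e^{-s/2}+\mu(Q>sg),\qquad s>0.
\]
It therefore suffices to prove that $\|Q\|_p\leq C_pg$ for all
$p\geq2$.

\emph{Step 2: Fourier transform in the vertical direction.}
Let
\[
\chi(y)=\Big(\frac{\sin(y/4L)}{y/4L}\Big)^2,\qquad y\in\ZZ.
\]
This function is summable, is at least $\frac12$ on $[0,3L]$, has
Lipschitz constant at most $C/L$, and satisfies $\sum_y\chi(y)^2\leq CL$.
Its Fourier transform is supported in $[-1/2L,1/2L]$, modulo $2\pi$.
Put $\psi=\chi\phi$ and $\hat\psi(q)=\sum_y\psi(y)e^{iqy}$.  For
$0\leq y<2L$,
\[
|\phi(y+\ell)-\phi(y)|\leq
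2|\psi(y+\ell)-\psi(y)|+C(\ell/L)|\psi(y+\ell)|.
\]
Also $\sum_\ell\ell^{-1}|e^{i\ell q}-1|^2\leq C\kappa(q)$, where
$\kappa(q)=\min(|q|,1/r)$.  Let $S=\{q:1/L\leq|q|\leq\pi\}$.  By
Parseval's identity,
\[
Q\leq C\int_S\kappa(q)|\hat\psi(q)|^2dq+\frac CL\sum_y\psi(y)^2.
\]
Newman's inequality gives $\|\phi(y)\|_{2p}^2\leq C_pg$, so the last
term has $L^p$ norm at most $C_pg$.  View $V=\sqrt\kappa\,\hat\psi$ as
a random element of the Hilbert space $\cH=L^2(S)$.  It remains to
show that $\|V\|_p\leq C_p\sqrt g$ for all $p\geq2$.

\emph{Step 3: martingales in the horizontal direction.}
Let $n=L/r$, and for $0\leq j<n$ let
\[
\eta_j(q)=\sum_y\chi(y)e^{iqy}\;\frac1r\sum_{x=jr}^{jr+r-1}\s(xe_1+ye_2).
\]
Then $\hat\psi=n^{-1}\sum_j\eta_j$.  By Parseval's identity and
Newman's inequality, the random element $\eta=(\eta_j)_{j<n}$ of
$\cH^n$ satisfies
\begin{equation}\label{eta_eq}
\|\eta\|_p^2\leq C_p\,nLg=C_p\,n^2rg.
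\end{equation}
For $j\in\ZZ$ let $\cF_j$ be generated by the spins $\s(x)$ with
$x_1<(j+1)r$.  Let $E_j$ denote conditional expectation given $\cF_j$,
and put $D_j=E_j-E_{j-1}$.  Note that $\eta_j$ is $\cF_j$-measurable.
We claim that
\begin{equation}\label{gap_eq}
\|E_{j-m}\eta_j(q)\|_2\leq e^{-c(m-1)r|q|}\,\|\eta_j(q)\|_2,
\qquad m\geq1,\ q\in S.
\end{equation}
To see this, reflect in the last column belonging to $\cF_{j-m}$.  By
the Cauchy--Schwarz inequality for the reflection-positive form, the
left-hand side is at most the Osterwalder--Schrader norm of
$\eta_j(q)$ with respect to this column.  After a translation, the
corresponding vector of $\cH_0$ is $T^{(m-1)r}v$, where $v$ is the
vector for $m=1$.  The norm of $v$ is at most $\|\eta_j(q)\|_2$.  The
spectral measure of $v$ is absolutely continuous with respect to
$\nu$.  By the support property of $\chi$, it is carried by vertical
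momenta $q'$ with $|q'|\geq|q|-1/2L\geq|q|/2$.  Now
Lemma~\ref{cone_lem} gives~\eqref{gap_eq}.

Let $b=b(q)=\lceil1/(r\kappa(q))\rceil$.  Then $br|q|\geq1$,
$b\kappa\leq2/r$ and $b\leq2n$ on $S$.  For $m\geq0$ define
\[
V_m(q)=\frac{\sqrt{\kappa(q)}}n\sum_{j=0}^{n-1}
\big(E_{j-mb}-E_{j-(m+1)b}\big)\eta_j(q).
\]
By~\eqref{gap_eq} we have $V=\sum_{m\geq0}V_m$ in $L^2$.  We may write
$V_m$ as a finite sum $\sum_a\Pi_{m,a}D_a\eta$, where the deterministic
operators $\Pi_{m,a}:\cH^n\to\cH$ are given by
\[
(\Pi_{m,a}f)(q)=\frac{\sqrt{\kappa(q)}}n
\sum_{j:\,mb\leq j-a<(m+1)b}f_j(q).
\]
The sum has at most $b$ terms, so
\begin{equation}\label{Pi_eq}
|(\Pi_{m,a}f)(q)|^2\leq\frac2{n^2r}
\sum_{j:\,j-a\geq mb}|f_j(q)|^2.
\end{equation}
In particular $\|\Pi_{m,a}\|^2\leq2/(n^2r)$.

Burkholder's inequality~\cite{burkholder} states that if the
increments of one Hilbert-space valued martingale are dominated in
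norm by those of another, then for $p\geq2$ its $L^p$ norm is at most
$p-1$ times that of the other.  With~\eqref{eta_eq} this gives
\[
\|V_m\|_p\leq C_p\sqrt g\qquad\mbox{for all }m\geq0,\ p\geq2.
\]
For $p=2$ and $m\geq1$ we can do better.  Using orthogonality of
martingale increments and~\eqref{Pi_eq}, and then~\eqref{gap_eq}
and~\eqref{eta_eq}, we find
\[
\|V_m\|_2^2\leq\frac2{n^2r}\sum_{j=0}^{n-1}\int_S
\|E_{j-mb}\eta_j(q)\|_2^2\,dq\leq Ce^{-cm}g,
\]
since $(mb-1)r|q|\geq m-1$.  H\"older's inequality between the
exponents $2$ and $2p$ yields $\|V_m\|_p\leq C_pe^{-c_pm}\sqrt g$.
Summing over $m$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{proof_sec}

\subsection{The infrared bound and proof of Theorem~\ref{three_thm}}

Let $D=d$ if $\b<\oo$ and $D=d+1$ if $\b=\oo$, so that $D\geq3$.
Take $\l\in[\l_\crit/2,\l_\crit)$.  In this subsection constants may
depend on $d,\b,\d$, but not on $\l$.

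The infrared bound~\cite[Theorem~1.2]{bjo_irb} concerns zero field and
periodic boundary conditions in space and time.  It says that the
Fourier transform of the two-point function at $(k,\ell)\neq0$ is at
most
\begin{equation}\label{irb_eq}
\frac{48}{2\l\sum_{j=1}^d(1-\cos k_j)+\ell^2/2\d}.
\end{equation}
(If $\d=0$ only the modes with $\ell=0$ are present, and this is the
bound of~\cite{fss}.)  Let $\cG$ be the function on $\KK$ with Fourier
transform~\eqref{irb_eq}.  For every finite positive measure $\pi$ on
$\KK$ with bounded support,
\begin{equation}\label{form_eq}
\iint\el\s(z)\s(z')\er_0\,\pi(dz)\pi(dz')
\leq\iint\cG(z-z')\,\pi(dz)\pi(dz').
\end{equation}
Indeed, one bounds the free two-point function by the periodic one and
expands in a Fourier series.  Since $\l<\l_\crit$, the zero mode does
not contribute in the infinite-volume limit.  This is carried out for
uniform $\pi$ in~\cite[proof of Lemma~4.1]{bjo_van}, and only
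positivity of $\pi$ is used there.

The function $\cG$ is a Green function:
$\cG(x,t)=48\int_0^\oo P_s(x)\varphi_s(t)\,ds$.  Here $P_s$ is the
kernel of continuous-time simple random walk, and $\varphi_s$ is the
centred Gaussian density of variance $s/\d$, wrapped around the circle
if $\b<\oo$ (and equal to $1/\b$ if $\d=0$).  We have
$P_s(x)\leq C(1+s)^{-d/2}e^{-c\|x\|/\sqrt{1+s}}$, and on the circle
$\varphi_s\leq C(1+s^{-1/2})$.  Integration gives the usual bound
$\cG(z)\leq C(1+\|z\|)^{2-D}$.

We use~\eqref{form_eq} twice.  Taking $\pi$ uniform on an $L$-chain
gives
\begin{equation}\label{v3_eq}
v_L\leq\frac C{L^2}\sum_{i,j=1}^L\frac1{1+|i-j|}
\leq\frac{C\log(2L)}L.
\end{equation}
Taking $\pi$ uniform on $\{\|z\|\leq2L\}$ gives
$\int_{\|z\|\leq L}\el\s(0)\s(z)\er_0\,dz\leq CL^2$, because the
two-point function is nonnegative and translation invariant.

Now apply Proposition~\ref{diff_prop} with $U=\ZZ^d$.  By the {\sc ghs}
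inequality the integral is at most $CL^2$.  By Chebyshev's inequality
$\mu_\g(\bar\s_\bz\leq0)\leq v_L/M^2$.  Thus
\[
\g M'\leq C\g L^2+C\sqrt{\log(2L)/L}.
\]
For $\g\leq\frac12$ choose $L=\lceil\g^{-2/5}|\log\g|^{1/5}\rceil$.
The right-hand side is then at most $C\g^{1/5}|\log\g|^{2/5}$.  Since
$M^+(\l)=0$, integration from $0$ gives
\[
M(\l,\g)\leq C\g^{1/5}|\log\g|^{2/5}.
\]
By left-continuity, this bound and~\eqref{v3_eq} hold also at
$\l=\l_\crit$.  This proves the first claim.

It is enough to prove the other two claims for small $\eps$ and large
$n$.  Let $m=A\eps^{1/4}|\log\eps|^{1/2}$ with $A\geq1$.  For small
$\eps$ the first claim gives
$M(\l_\crit,3d\eps m)\leq CA^{1/5}\eps^{1/4}|\log\eps|^{1/2}$.  This is
less than $m$ if $A$ is large, and Lemma~\ref{extra_lem} gives the
second claim.  The third follows from Lemma~\ref{boundary_lem} with
$s=n^{-5}$, together with~\eqref{v3_eq}.\qed

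\subsection{Proof of Theorem~\ref{two_thm}}

We use the notation of Section~\ref{block_sec}, adding a subscript to
$G$ and $g$ when the field needs to be shown.  Fix $\l>0$ and write
$M(\g)=M(\l,\g)$.  Constants are absolute until the last paragraph of
the proof.  The length scale associated with the field is
\[
\xi=\xi(\g)=(hM)^{-1/2}.
\]
It is continuous in $\g$ and decreases strictly from $\oo$ to $0$.
By concavity, $M^2\xi^2=M/h$ is nonincreasing in $\g$.

\begin{lemma}\label{flat_lem}
There is an absolute constant $k_0\geq4$ with the following property.
Let $k\geq k_0$ be an integer and $r$ a power of two.  If
\[
\xi\geq2^kr,\qquad M^2\geq k^{-1/2}g(r),\qquad M^2\xi^2\geq\b\d,
\]
then $\g M'\leq k^{-2}M$.
\end{lemma}

\begin{proof}
Write $g=g(r)$.  Let $N\in[k^{10},2k^{10})$ and $\Xi\in(\xi/2,\xi]$ be
powers of two, and put
\[
L_-=\Xi/N^3,\qquad R=\Xi/N^2,\qquad L=\Xi/N,\qquad L_+=\Xi N.
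\]
If $k_0$ is large then $L_-\geq2^{k/2}r$.  We apply
Proposition~\ref{diff_prop} with $U=\ZZ^2$ and this $L$.
By~\eqref{g2_eq}, its first term is at most
\begin{equation}\label{short_eq}
h\sum_{\|x\|\leq L}G(\|x\|)\leq ChL^2g\leq Ck^{1/2}N^{-2}M,
\end{equation}
where we used $h\xi^2=1/M$.

For the second term, fix an $L$-chain $\bz$ and let
$A_\pm=L^{-1}\sum_jB_{L_\pm}(z_j)$.  We estimate the three terms in
\begin{equation}\label{three_eq}
\bar\s_\bz-M=(\bar\s_\bz-A_-)+(A_--A_+)+(A_+-M).
\end{equation}
The first is an average, over $y\in\ZZ^2$ with $\|y\|<L_-$, of the
variables $L^{-1}\sum_j(\s(z_j)-\s(z_j+y))$.  Each of these has second
moment
\[
\frac1{L^2}\sum_{i,j=1}^L
\big(2G(z_i-z_j)-G(z_i-z_j+y)-G(z_i-z_j-y)\big).
\]
When $|i-j|\leq R$ we bound the summand by $2G(|i-j|)$.  When
$|i-j|>R$ we bound it by $CgL_-/R$, using~\eqref{grad_eq}
and~\eqref{g2_eq}.  Another use of~\eqref{g2_eq} gives
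\[
\|\bar\s_\bz-A_-\|_2^2\leq C\Big(\frac RL+\frac{L_-}R\Big)g
\leq Ck^{1/2}N^{-1}M^2.
\]
There are $4\log_2N$ doublings between $L_-$ and $L_+$.  So
Proposition~\ref{block_prop} and translation invariance give
\[
\|A_--A_+\|_{40}\leq C(\log N)\sqrt{g/k}\leq Ck^{-1/4}(\log k)\,M.
\]
Finally, by Lemma~\ref{var_lem},
\[
\|A_+-M\|_2^2\leq2M^2\xi^2/L_+^2\leq8M^2/N^2.
\]
If $\bar\s_\bz\leq0$, then one of the terms in~\eqref{three_eq} has
absolute value at least $M/3$.  By Markov's inequality,
\[
\mu(\bar\s_\bz\leq0)\leq
C\big(k^{1/2}N^{-1}+k^{-10}(\log k)^{40}+N^{-2}\big)\leq Ck^{-9},
\]
uniformly in $\bz$.  Together with~\eqref{short_eq} this gives
$\g M'\leq Ck^{-4}M$, which is at most $k^{-2}M$ if $k_0$ is large.
\end{proof}

The bound $k^{-2}$ is summable.  So the hypotheses of
Lemma~\ref{flat_lem}, if they hold with room to spare, persist as the
field is removed, and they force spontaneous magnetization.  The next
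lemma is the contrapositive of this statement.

\begin{lemma}\label{drop_lem}
Let $\l<\l_\crit$, let $k\geq k_0$, and let $r$ be a power of two.  If
$\xi(\g)\geq2^kr$, then
\[
M(\g)^2\leq4k^{-1/2}g_\g(r)+\b\d\,\xi(\g)^{-2}.
\]
\end{lemma}

\begin{proof}
Suppose not.  Since $M^+(\l)=0$, there is $\g_*\in(0,\g)$ with
$M(\g_*)=M(\g)/2$.  Let $s\in[\g_*,\g]$, and let $j\geq0$ be such that
$4^{-j-1}<s/\g\leq4^{-j}$.  Then $\xi(s)\geq2^{k+j}r$ and
$M(s)^2\xi(s)^2\geq\b\d$.  Also, by Griffiths' inequalities,
\[
M(s)^2\geq k^{-1/2}g_\g(r)\geq(k+j)^{-1/2}g_s(r).
\]
So Lemma~\ref{flat_lem} applies at the field $s$, with $k+j$ in place
of $k$.  Integrating $M'/M$ from $\g_*$ to $\g$ gives
\[
\log2\leq\log4\sum_{j\geq0}(k+j)^{-2}\leq\frac{\log4}{k-1},
\]
which is false for $k\geq4$.
\end{proof}

We can now finish the proof.  Let $\l<\l_\crit$, and fix
$k=\max(k_0,10^5)$ and $\a=1/k$.  For $j\geq0$ define $\g_j$ by
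$\xi(\g_j)=2^j$, and put
\[
u_j=M(\g_j)^2+\b\d\,4^{-j}.
\]
By Lemma~\ref{var_lem} and Griffiths' inequalities,
\begin{equation}\label{Gu_eq}
G_\g(n)\leq5u_i\qquad\mbox{whenever }0\leq\g\leq\g_i
\mbox{ and }n\geq2^i.
\end{equation}
Apply Lemma~\ref{drop_lem} with $\g=\g_{j+k}$ and $r=2^j$, and bound
$g_\g(r)$ using~\eqref{g_eq} and~\eqref{Gu_eq}.  The result is
\[
u_{j+k}\leq8k^{-1/2}2^{-j}\Big(1+5\sum_{i=0}^{j-1}2^iu_i\Big)
+2\b\d\,4^{-j-k},\qquad j\geq0.
\]
Let $A=2(1+\b\d)$.  We claim that $u_j\leq A2^{-\a j}$ for all $j$.
For $j<k$ this holds because $u_j\leq1+\b\d$.  If it holds for all
indices less than $j+k$, then
$\sum_{i<j}2^iu_i\leq2A2^{(1-\a)j}$, and so
\[
u_{j+k}\leq\big(88k^{-1/2}+4^{-k}\big)A2^{-\a j}
\leq\tfrac12A2^{-\a j}=A2^{-\a(j+k)}.
\]
This proves the claim.

If $2^j\leq\xi(\g)<2^{j+1}$, then $M(\g)^2\leq u_j\leq2A\xi(\g)^{-\a}$.
The bound $M(\g)^2\leq2A\xi(\g)^{-\a}$ is trivial if $\xi(\g)<1$.
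Since $\xi^{-2}\leq\b\g$, and using~\eqref{Gu_eq} at zero field, we
arrive at
\begin{equation}\label{final_eq}
M(\l,\g)^2\leq2A(\b\g)^{\a/2},\qquad G_0(n)\leq10An^{-\a},
\end{equation}
for all $\g>0$ and $n\geq1$.  The constants do not depend on
$\l<\l_\crit$, so by left-continuity~\eqref{final_eq} holds at
$\l=\l_\crit$.  In particular $M^+(\l_\crit)=0$.

Take $a=\a/4$, and now allow constants to depend on $\b$ and $\d$.
The inequality $G_0(z)\leq G_0(\|z\|)$ follows by letting
$\g\downarrow0$ in the corresponding inequality of Section~\ref{rp_sec},
or directly from reflection positivity at $\g=0$.  So~\eqref{final_eq}
gives the stated bounds on $M(\l_\crit,\g)$ and on the two-point
function, as well as $v_L\leq CL^{-\a}$.  Lemma~\ref{boundary_lem} with
$s=n^{-2}$ gives $m_n(\l_\crit)\leq Cn^{-\a/2}\log n$ for large $n$,
which implies the bound on $m_n$.  Finally let $m=C'\eps^a$.  If
$m\leq1$ then $M(\l_\crit,6\eps m)\leq C(6\eps)^a<m$ for $C'$ large,
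so $M^+(\l_\crit+\eps)\leq m$ by Lemma~\ref{extra_lem}.  If $m>1$ there
is nothing to prove.\qed

\section{Appendix: an inequality for reversible Markov chains}

The following lemma was used in Proposition~\ref{block_prop}.  It has
the form of de la Pe\~na's inequality for conditionally symmetric
martingales~\cite{pena}.  That reversibility can take the place of the
martingale property is an idea going back to Lyons and Zheng~\cite{lz}.

\begin{lemma}\label{rev_lem}
Let $(X_j)$ be a stationary reversible Markov chain, $f$ a bounded
real measurable function, and $\Delta_j=f(X_{j+1})-f(X_j)$.  Then for
every $n\geq1$,
\[
\EE\Big[\exp\Big(\sum_{j=0}^{n-1}\big(\Delta_j-\tfrac12\Delta_j^2\big)
\Big)\Big]\leq1.
\]
\end{lemma}

\begin{proof}
On the complex $L^2$ space of the stationary law, with inner product
$(\cdot,\cdot)$, consider the bounded operator
\[
(A\psi)(x)=\EE\big[(1+\tanh\Delta_0)\psi(X_1)\mid X_0=x\big].
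\]
Exchanging $X_0$ and $X_1$ preserves their joint law and changes the
sign of $\Delta_0$.  Therefore
\[
|(\psi,A\psi)|\leq\EE\big[(1+\tanh\Delta_0)|\psi(X_0)\psi(X_1)|\big]
=\EE|\psi(X_0)\psi(X_1)|\leq(\psi,\psi).
\]
Thus $A$ has numerical radius at most $1$.  By Berger's power
inequality (see~\cite{pearcy}), so does $A^n$.  The Markov property
then gives
\[
\EE\Big[\prod_{j=0}^{n-1}(1+\tanh\Delta_j)\Big]=(1,A^n1)\leq1.
\]
It remains to note that $1+\tanh s=e^s/\cosh s\geq e^{s-s^2/2}$.
\end{proof}

\end{document}
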